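# The Goresky–Hingston product is nilpotent except in rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goresky and Hingston proved that loop cohomology classes are level nilpotent when all closed geodesics are nondegenerate, and that a non-nilpotent class exists when all geodesics are closed. We give a topological dichotomy, valid over every field. If the universal cover of a closed manifold $M$ is compact with singly generated cohomology, the loop cohomology ring is eventually periodic and finitely generated. Otherwise every product of $\operatorname{cat}(M)+2$ classes is zero. In the first case we prove resonance over every field, which reverses the Goresky–Hingston inequalities up to a constant. We also answer a question of Eliashberg negatively.

## 1. Results

Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge2$. Coefficients lie in a field $\mathbb F$, and $M$ is oriented unless $\operatorname{char}\mathbb F=2$. Let $\Lambda$ be the free loop space and $\Lambda_0$ the constant loops.

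Given a Riemannian metric, let $\Lambda^{<t}$ be the loops of length less than $t$. For a homology class $X$, let $\operatorname{Cr}X$ be the infimum of those $t$ for which $X$ comes from $\Lambda^{<t}$. For a cohomology class $\alpha$, let $\operatorname{Cr}\alpha$ be the supremum of those $t$ for which $\alpha$ vanishes on $\Lambda^{<t}$. These are the critical levels of [GH], by [GH, Prop. 2.2].

Goresky and Hingston [GH] constructed a product $\circledast$ of degree $n-1$ on $\mathcal H=H^*(\Lambda,\Lambda_0)$. With $*$ the Chas–Sullivan product, they proved
$$\operatorname{Cr}(X*Y)\le \operatorname{Cr}X+\operatorname{Cr}Y,\qquad \operatorname{Cr}(\alpha\circledast\beta)\ge \operatorname{Cr}\alpha+\operatorname{Cr}\beta. \tag{1}$$
Both of their structure theorems for $\mathcal H$ require a special metric.

* If all closed geodesics are nondegenerate, every $\alpha\ne0$ is *level nilpotent*: $\operatorname{Cr}(\alpha^{\circledast N})>N\operatorname{Cr}\alpha$ for some $N$ [GH, Thm. 1.9].
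* If all geodesics are closed, simple and of the same length, then $\operatorname{Gr}\mathcal H\cong H^*(SM)[T]_{\ge1}$, where $SM$ is the unit sphere bundle. In particular $\mathcal H$ is finitely generated and not nilpotent [GH, Thm. 1.13].

Say that $M$ has **rank one over $\mathbb F$** if $\pi_1M$ is finite and the algebra $H^*(\widetilde M;\mathbb F)$ is generated by one element. We normalize the Lusternik–Schnirelmann category so that $\operatorname{cat}M\le n$.

**Theorem A.**

1. *If $M$ does not have rank one over $\mathbb F$, then the $\circledast$-product of any $\operatorname{cat}(M)+2$ classes in $\mathcal H$ is zero.*
2. *If $M$ has rank one over $\mathbb F$, there is a non-nilpotent homogeneous class $T\in\mathcal H$ such that multiplication by $T$ is an isomorphism in all large degrees. Hence $\mathcal H$ is a finitely generated ring.*
3. *In part 1, $\operatorname{cat}(M)+2$ cannot be replaced by $\operatorname{cat}(M)$, nor by a constant independent of $M$.*

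Outside rank one, level nilpotence in $\mathcal H$ thus improves to actual nilpotence, with a uniform exponent and no hypothesis on the metric.

**Corollary.** *Let $M$ be simply connected. Then $\mathcal H$ is finitely generated if and only if $M$ has rank one over $\mathbb F$. Every homogeneous class in $H^*(\Lambda,\Lambda_0;\mathbb Z)$ is nilpotent if and only if $M$ does not have rank one over $\mathbb Q$.*

**Theorem B.** *Let $M$ have rank one over $\mathbb F$. For every Riemannian metric there are $\lambda>0$ and $C$ with the following properties.*

1. *Every nonzero homogeneous class $X$ in $H_*(\Lambda)$ or in $\mathcal H$ satisfies $|\operatorname{Cr}X-\lambda\deg X|\le C$.*
2. *A class in $H_*(\Lambda^{<t})$ that dies in $\Lambda$ already dies in $\Lambda^{<t+C}$.*

*In particular, for nonzero products of homogeneous classes, both inequalities (1) are equalities up to a bounded error.*

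For a metric $g$, let $d_g(t)$ be the largest degree in which $H_*(\Lambda^{\le t};\mathbb Q)\to H_*(\Lambda;\mathbb Q)$ is nonzero. Eliashberg asked whether
$$d_g(t_1+t_2)\le d_g(t_1)+d_g(t_2)+C$$
with $C$ independent of the metric [GH, §9.5]. Goresky and Hingston proved this when $\mathcal H$ is finitely generated over $\mathbb Q$ [GH, Thm. 9.6]. By Theorem A it therefore holds in rank one over $\mathbb Q$. It fails in general.

**Theorem C.** *On $S^2\times S^2$ there are metrics $g_k$, $k\ge1$, and numbers $t_0,t_1>0$ with $d_{g_k}(t_0)\le4$ and $d_{g_k}(t_1)\ge2k+1$. Hence Eliashberg's question has a negative answer.*

### Previous results

Vanishing of the coproduct dual to $\circledast$ was known for special families. These include simply connected compact Lie groups of rank at least two (Stegemeyer [S]) and products of two manifolds with zero Euler characteristic (Kupper–Stegemeyer [KS]). Clivio [C] showed that the *based* coproduct vanishes when $\pi_1M$ is infinite, and computed it for quotients of spheres. Cieliebak, Oancea and Shelukhin [COS] computed the rings for complex, quaternionic and Cayley projective spaces. I know of no earlier general nilpotence theorem for $\mathcal H$, and no earlier negative answer to Eliashberg's question.

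The key step for Theorem A is Proposition 3.2. For simply connected manifolds, its conclusion follows from inertness of the top cell. Inertness is known over $\mathbb Q$ (Halperin–Lemaire [HL]) and in large characteristic (Félix–Tanré [FT]). Our argument works in every characteristic. The passage from based to free loops is modelled on the classical cup-length estimate.

Property B.1 is called resonance. It was proved:

* by Hingston and Rademacher [HR] for $S^n$, $n>2$;
* in [COS] for $\mathbb CP^h$, $\mathbb HP^h$ and $\mathbb OP^2$ when $\operatorname{char}\mathbb F$ equals the Euler characteristic, and for quotients of spheres;
* by Chen, Deng and Zhang [CDZ], together with B.2, over $\mathbb F_2$ for the simply connected compact rank one symmetric spaces.

The first two papers also treat Finsler metrics. The third credits its strategy to a September 2026 preprint of OpenAI on spheres. Our proof of Theorem B uses the cut square and the Mayer–Vietoris transfer of [CDZ]. What is new is the generality: every field and every rank one manifold, for instance $\mathbb CP^2$ over $\mathbb Q$.

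## 2. Conventions

Paths are of class $H^1$. Write $P_{X,Y}$ for the paths from $X\subset M$ to $Y\subset M$, and put $\Omega=P_{p,p}$. The Pontryagin algebra $A=H_*(\Omega)$ is a Hopf algebra, with coproduct $\Delta$, counit $\epsilon$ and antipode $S$. Signs depending only on degrees play no role and are written $\pm$.

We recall the product from [GH, §8.1]. Write a loop as the pair $(\gamma_1,\gamma_2)$ of its halves. Let $\mathcal F=\{\gamma:\gamma(0)=\gamma(\frac12)\}$, let $\mathcal D\subset\mathcal F$ be the loops with a constant half, and put $W=(\Lambda\setminus\mathcal F)\cup\mathcal D$. There is a Thom isomorphism $\operatorname{Th}:H^*(\mathcal F,\mathcal D)\to H^{*+n}(\Lambda,W)$ and a map
$$J:(\Lambda,\Lambda_0)\times(I,\partial I)\to(\Lambda,W),\qquad J(\gamma,s)=(\gamma|_{[0,s]},\gamma|_{[s,1]}).$$
The product is
$$\alpha\circledast\beta=\pm J^*\operatorname{Th}\big((\alpha\times\beta)|_{\mathcal F}\big)/[I]. \tag{2}$$

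All these spaces are bundles over $M$ by evaluation at $0$. We write $\Lambda_K$ and $W_K$ for the parts over $K\subset M$. The maps in (2), and the homotopies proving associativity [GH, App. E], lie over $M$. Consequently:

* The product is defined and associative on $H^*(\Lambda_U,U)$ for open $U\subset M$, and on $H^*(\Omega,p)$. It commutes with restriction (see also [GH, Prop. 8.5]).
* It is bilinear over $H^*(M)$, up to sign.
* It is defined with coefficients in local systems pulled back from $M$.

We use the following theorem, due to Vigué-Poirrier and Sullivan [VS] in characteristic zero and to McCleary [M] in positive characteristic.

> **(B)** If $X$ is a simply connected finite complex and the numbers $\dim H_j(\Omega X;\mathbb F)$ are bounded, then $H^*(X;\mathbb F)$ is generated by one element.

In [VS] the hypothesis concerns the free loop space. It follows from ours by the Serre spectral sequence.

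## 3. The cutting map

Take points $x,y,p$ with $y\ne p$. Since $P_{x,M}$ is contractible, inclusion and the Thom isomorphism define
$$\delta:\widetilde H_j(P_{x,y})\to\widetilde H_j(P_{x,M\setminus p})\cong H_{j+1}(P_{x,M},P_{x,M\setminus p})\cong H_{j+1-n}(P_{x,p}).$$
Geometrically, $\delta$ cuts a path where it meets $p$ and keeps the first piece.

Whether $\delta$ vanishes in a given degree does not depend on the three points. Indeed, changing $x$ changes $P_{x,M}\to M$ by a fibre homotopy equivalence, and diffeomorphisms act transitively on pairs $(y,p)$. When $M$ is simply connected, we identify each $H_*(P_{x,y})$ with $A$ by attaching fixed paths.

**Lemma 3.1.** *Let $M$ be simply connected and $j>0$. If $\delta(A_j)=0$, then $\delta(a)\cdot A_j=0$ for every $a$ of positive degree.*

*Proof.* Let $\hat a\in H_*(P_{x,M},P_{x,y})$ have boundary $a$. Fix a point $q$ and put $Q=P_{M\setminus y,\,q}$. The composable pairs form a closed cooriented submanifold of codimension $n$ in $P_{x,M}\times Q$. This submanifold is disjoint from $P_{x,y}\times Q$. Its Gysin map, followed by concatenation, gives a pairing
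$$H_*(P_{x,M},P_{x,y})\otimes H_*(Q)\to H_{*-n}(P_{x,q}).$$

The subspace $P_{x,M}\times P_{p,q}$ meets the submanifold transversally in $P_{x,p}\times P_{p,q}$. So, for $b\in A_j=H_j(P_{p,q})$, the pairing of $\hat a$ with the image of $b$ in $H_j(Q)$ is $\pm\delta(a)b$.

Reversing paths turns $P_{p,q}\to Q$ into $P_{q,p}\to P_{q,M\setminus y}$. This is the inclusion defining $\delta$, with $p$ and $y$ exchanged. Hence the image of $b$ in $H_j(Q)$ is zero. ∎

**Proposition 3.2.** *If $M$ does not have rank one over $\mathbb F$, then $\delta=0$.*

*Proof.* First let $M$ be simply connected, and suppose $\delta\ne0$. Let $m$ be the least degree in which $\delta$ is nonzero. Choose $a\in A_m$ with $z=\delta(a)\ne0$, and put $e=\deg z=m+1-n$.

*Step 1: $A_j=0$ for $e<j<m$, and $\dim A_e=1$.*

Let $b\in A_j$ with $0<j<m$, and write $\Delta b=\sum b'\otimes b''$. By Lemma 3.1, $zb'=\epsilon(b')z$ in every term. Compute $\sum\Delta(zb')(1\otimes Sb'')$ first by the Hopf algebra axioms and then by this relation. We get
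$$\Delta(z)(b\otimes1)=\Delta(z)(1\otimes Sb).$$
Compare the components in $A_j\otimes A_e$. On the left the component is $\pm b\otimes z$.

If $j>e$, the component on the right is zero, so $b=0$. If $j=e$, it is $z\otimes Sb$, so $b$ is a multiple of $z$. If $e=0$, then $\dim A_e=1$ holds trivially.

*Step 2: the Betti numbers of $\Omega$ are bounded.*

Choose a quasi-isomorphic differential subalgebra $R\subset C^*(M)$ with $R^0=\mathbb F$ and $R^1=0$. Let $E=R\otimes V\to\mathbb F$ be a minimal semifree resolution. By the Eilenberg–Moore theorem, $V^j\cong H^j(\Omega)$.

Minimality says that the differential maps $V$ into $R^{\ge2}\otimes V$. Hence it maps $V^j$ into $R\otimes V^{<j}$, and $E'=R\otimes V^{\le e}$ is a differential submodule. By Step 1, the quotient is $E''=R\otimes V^{\ge m}$.

Filtering $E'$ by degree in $V$ shows that $H^j(E')=0$ for $j>n+e=m+1$, and that $\dim H^{m+1}(E')\le\dim V^e=1$. Also $H^j(E'')\cong H^{j+1}(E')$ for $j\ge1$. Thus $H^*(E'')$ is concentrated in degree $m$ and has dimension at most one.

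By minimality, $H^m(E'')=V^m$. So the projection $E''\to V^m$ is a minimal resolution of the trivial module $V^m$. Therefore
$$V^{\ge m}\cong\operatorname{Tor}_R(\mathbb F,V^m)\cong V\otimes V^m.$$
This gives $\dim V^{j+m}\le\dim V^j$ for all $j\ge0$. Each $V^j$ is finite-dimensional, so the dimensions are bounded. By (B), $M$ has rank one. This settles the simply connected case.

*Step 3: arbitrary fundamental group.*

The map $\delta$ vanishes on $\widetilde H_0$ for degree reasons. In positive degrees, lift paths to $\widetilde M$. By excision, the components of $\delta$ are the maps
$$H_j(P_{\tilde x,\tilde y})\to H_j(P_{\tilde x,\widetilde M\setminus\tilde p}), \tag{3}$$
where $\tilde y$ and $\tilde p$ range over the lifts of $y$ and $p$. If $\pi_1M$ is finite, each of these is the map $\delta$ of $\widetilde M$, and we are done.

If $\pi_1M$ is infinite (compare [C]), take $x=y$. The paths in a cycle representing $b\in H_j(P_{\tilde x,\tilde y})$ miss some point $p'$ of the noncompact manifold $\widetilde M$. Shrinking these paths to their initial point kills $b$ in $P_{\tilde x,\widetilde M\setminus p'}$. Some isotopy fixing $\tilde x$ and $\tilde y$ carries $p'$ to $\tilde p$, and it fixes the class $b$. So (3) is zero. ∎

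## 4. Proof of Theorem A, parts 1 and 3

Put $\Omega^\circ=\{\gamma\in\Omega:\gamma(\frac12)\ne p\}\subset W_p$. Fix a short embedded arc $\varrho$ from $p$ to $y$, and let a bar denote reversal of paths. Define $j_0,j_1:\Omega\to\Omega^\circ$ by
$$j_0(\gamma)=(\varrho,\bar\varrho\gamma),\qquad j_1(\gamma)=(\gamma\varrho,\bar\varrho).$$
Shrinking $\varrho$ shows that $j_i$ is homotopic to $J(\cdot,i)$ within $W_p$. Hence, for $a\in A$,
$$\partial J_*(a\times[I])=\pm(j_{1*}a-j_{0*}a)\quad\text{in }H_*(W_p). \tag{4}$$
The map $j_0$ is a homotopy section of both inclusions $\Omega^\circ\subset\Omega$ and $W_p\subset\Omega$. So **the boundary maps of the pairs $(\Omega,\Omega^\circ)$ and $(\Omega,W_p)$ are injective**.

**Lemma 4.1.** *If $\delta=0$, then $J:(\Omega,p)\times(I,\partial I)\to(\Omega,W_p)$ is zero on homology.*

*Proof.* The map $(\gamma_1,\gamma_2)\mapsto(\gamma_1,\gamma_1\gamma_2)$ is a homotopy equivalence $\Omega^\circ\to P_{p,M\setminus p}\times\Omega$. Up to homotopy, it turns $j_0$ into $(\mathrm{const},\mathrm{id})$ and $j_1$ into $(\iota,\mathrm{id})$, where $\iota(\gamma)=\gamma\varrho$.

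The hypothesis says that $\iota$ and the constant map agree on homology. Since $(\iota,\mathrm{id})_*=(\iota_*\otimes1)\Delta$, we get $j_{0*}=j_{1*}$. Now use (4), the injectivity of $\partial$, and the surjectivity of $A\to H_*(\Omega,p)$. ∎

**Proof of A.1.** Suppose $M$ is covered by $s$ open sets over which the bundle $\operatorname{Diff}(M)\to M$, $\phi\mapsto\phi(p)$, has sections. We may take $s=\operatorname{cat}(M)+1$, since the bundle is trivial over an open set that is contractible in $M$. Using a fine triangulation, write $M=K_1\cup\dots\cup K_s$, where each subcomplex $K_i$ lies in one of these sets.

Let $K$ be one of the $K_i$. A section $x\mapsto\phi_x$ gives a homeomorphism
$$K\times\Omega\to\Lambda_K,\qquad (x,\gamma)\mapsto\phi_x\circ\gamma.$$
It identifies the constant loops with $K\times p$, the space $W_K$ with $K\times W_p$, and the map $J$ with $\mathrm{id}_K\times J$.

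*Claim. If $\alpha\in\mathcal H$ vanishes over a subcomplex $L$, then $\alpha\circledast\beta$ vanishes over $L\cup K$ for every $\beta\in\mathcal H$.*

The class $\alpha$ vanishes over an open regular neighbourhood of $L$. Hence $\zeta=\operatorname{Th}((\alpha\times\beta)|_{\mathcal F})$ vanishes over $L$. Its restriction over $L\cup K$ therefore lifts to
$$H^*(\Lambda_{L\cup K},W_{L\cup K}\cup\Lambda_L)\cong H^*\big((K,K\cap L)\times(\Omega,W_p)\big).$$
Excision applies here because we have bundle pairs and subcomplexes are neighbourhood deformation retracts.

In the same way, the cohomology of the source of $J$ over $L\cup K$, relative to the part over $L$, is
$$H^*\big((K,K\cap L)\times(\Omega,p)\times(I,\partial I)\big).$$
Between these two groups, $J^*$ becomes $(\mathrm{id}\times J)^*$. This is zero by Proposition 3.2, Lemma 4.1 and the Künneth theorem. So $J^*\zeta$ vanishes over $L\cup K$, which proves the claim.

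Start with $L=\emptyset$ and apply the claim $s$ times. Every product of $s+1$ classes is then zero. ∎

For a Lie group one can take $s=1$. The product then vanishes identically outside rank one, as in [S].

**Proof of A.3.** Let $N=\mathbb CP^m$ and $M=\mathbb P(\mathcal O(1)\oplus\mathcal O)$, with projection $\pi:M\to N$. Then $b_2(M)=2$, so $M$ does not have rank one. Cup length and simple connectivity give $\operatorname{cat}M=m+1$. There is a section $i:N\to M$ whose normal Euler class is a generator $v\in H^2(N)$.

The Thom class of the diagonal of $M$ restricts to $v$ times that of $N$. By (2),
$$i^*(\alpha\circledast\beta)=\pm v\cdot(i^*\alpha\circledast i^*\beta).$$
Let $\omega$ generate $H^1(\Lambda N,N)$ and put $\alpha=\pi^*\omega$. Then $i^*(\alpha^{\circledast r})=\pm v^{r-1}\omega^{\circledast r}$.

For the standard metric on $N$ the energy is perfect over every field [Z]. The class $\omega^{\circledast r}$ is supported at and above the $r$-th critical level. There it gives the Thom class of the negative bundle over the critical manifold $SN$ [GH, Thms. 13.2, 13.3]. Hence $v^{r-1}\omega^{\circledast r}\neq0$ whenever $v^{r-1}\ne0$ in $H^*(SN)$.

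By the Gysin sequence, this holds for $r=m$ over every field. It holds for $r=m+1$ when $\operatorname{char}\mathbb F$ divides $m+1$. ∎

## 5. Proof of Theorem A, part 2

Let $H^*(\widetilde M)=\mathbb F[v]/(v^{h+1})$, with $\deg v=d\ge2$ and $n=hd$. Put $\nu=n+d-2$.

**Lemma 5.1.** *Let $M$ be simply connected. Then $A_j\cong\mathbb F$ for $j=i\nu$ and $j=i\nu+d-1$, $i\ge0$, and $A_j=0$ otherwise. For $i\ge1$, the map $\delta:A_{i\nu}\to A_{(i-1)\nu+d-1}$ is an isomorphism.*

*Proof.* The space $\operatorname{Tor}_{H^*(M)}(\mathbb F,\mathbb F)$ has one generator in each homological degree. The generators of homological degrees $2i$ and $2i+1$ have total degrees $i\nu$ and $i\nu+d-1$. Thus total degree increases strictly with homological degree. Eilenberg–Moore differentials raise the first and lower the second, so they vanish. This gives $A$ as a graded vector space.

The Serre spectral sequence of $(P_{x,M\setminus p},P_{x,y})$ has $E^2_{s,t}=\widetilde H_s(M\setminus p)\otimes A_t$. The first factor vanishes unless $0<s<n-1$, and for such $s$ we have $A_{i\nu-s}=0$. Hence $H_{i\nu}(P_{x,M\setminus p},P_{x,y})=0$. So $\delta$ is onto in this degree. ∎

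Now allow $\pi_1M$ to be finite. Let $\Omega_e=\Omega\widetilde M$ be the identity component of $\Omega$. Choose generators $w\in H_\nu(\Omega_e)$ and $\omega\in H^{d-1}(\Omega_e)$, and extend $\omega$ by zero to $\Omega$.

**Lemma 5.2.** *There is $\kappa\ne0$ such that*
$$\langle\omega\circledast\beta,wb\rangle=\pm\kappa\langle\beta,b\rangle$$
*for all $\beta\in H^j(\Omega)$ and $b\in A_j$ with $j>0$. Hence, in positive degrees, multiplication by $w$ on $A$ and multiplication by $\omega$ on $H^*(\Omega)$ are bijections of degree $\nu$.*

*Proof.* Identify $H_{*+n}(\Omega,\Omega^\circ)$ with $A\otimes A$ by the Thom isomorphism. Define $c:A\to A\otimes A$ by
$$\partial c(a)=j_{1*}a-j_{0*}a.$$
This is possible because $j_0$ and $j_1$ are homotopic in $\Omega$ and $\partial$ is injective. It is a version of the avoiding-stick coproduct of [C].

By (4), $c(a)$ maps to $\pm J_*(a\times[I])$ in $H_*(\Omega,W_p)$. Therefore
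$$\langle\alpha\circledast\beta,a\rangle=\pm\langle\alpha\otimes\beta,c(a)\rangle.$$
Projecting loops to their first halves gives $(1\otimes\epsilon)c(a)=\pm\delta(a)$ when $\deg a>0$.

The space $\Omega$ acts on the pair $(\Omega,\Omega^\circ)$ on both sides, by prepending to the first half and appending to the second. The Thom isomorphism and $\partial$ respect these actions up to sign. If $o$ is the class of the point $(\varrho,\bar\varrho)$, then $\partial c(a)=ao-oa$. The identity $ab\,o-o\,ab=a(bo-ob)+(ao-oa)b$ gives
$$c(ab)=\pm(a\otimes1)c(b)\pm c(a)(1\otimes b).$$

Take $a=w$ and pair with $\omega\otimes\beta$. The first term contributes zero because $\nu>d-1$.

The class $c(w)$ has degree $d-1$ and is carried by pairs of loops whose product is contractible. So $(\omega\otimes1)c(w)=\kappa\cdot1$ with $\kappa=\pm\langle\omega,\delta w\rangle$. This is nonzero by (3) and Lemma 5.1. The formula follows.

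The formula shows that both multiplications are injective. By Lemma 5.1, their sources and targets have equal finite dimensions. ∎

**Proof of A.2.** Let $\Lambda_e$ be the contractible loops. Let $\mathcal L$ be the rank one local system on $M$ with fibre $H_{d-1}(\Omega_e)$. The fibre $(\Omega_e,p)$ of $(\Lambda_e,\Lambda_0)\to M$ has no cohomology below degree $d-1$. The Serre spectral sequence gives
$$H^{d-1}(\Lambda_e,\Lambda_0;\mathcal L)\cong H^0(M;\mathcal L^\vee\otimes\mathcal L)=\mathbb F.$$
So $\omega$ extends to a class $\hat\omega$ with coefficients in $\mathcal L$. We extend it by zero to the other components.

For $r=|\pi_1M|$, the system $\mathcal L^{\otimes r}$ is trivial. Put $T=\hat\omega^{\circledast r}\in\mathcal H$. It restricts to a nonzero multiple of $\omega^{\circledast r}$, so it is not nilpotent, by Lemma 5.2.

If $U\subset M$ is an open ball, restriction to a fibre and Lemma 5.2 show that multiplication by $T$ is an isomorphism on $H^j(\Lambda_U,U)$ for $j>0$. By (2), multiplication by $T$ is composed of pullbacks, products with fixed classes, and excision and suspension isomorphisms. It therefore commutes up to sign with Mayer–Vietoris sequences over $M$.

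Induction over a finite good cover, using the five lemma, shows that multiplication by $T$ is an isomorphism on $\mathcal H$ in all large degrees. Each degree of $\mathcal H$ is finite-dimensional, so $\mathcal H$ is a finitely generated $\mathbb F[T]$-module. ∎

**Proof of the Corollary.** A finitely generated nilpotent algebra is finite-dimensional. But $H^*(\Lambda;\mathbb Q)$ is infinite-dimensional [VS], and hence so is $\mathcal H$. With Theorem A, this proves the first statement.

If $M$ has rank one over $\mathbb Q$, an integral multiple of $T$ is not nilpotent. Suppose it does not. Then it does not have rank one over any $\mathbb F_p$. Otherwise its mod $p$ cohomology would lie in degrees at least two apart, there would be no $p$-torsion, and a lift of the generator would generate rationally.

For a homogeneous integral class $\alpha$, put $\beta=\alpha^{\circledast(\operatorname{cat}M+2)}$. By A.1, $\beta$ is killed by some integer $q>0$ and is divisible by every prime. Some power $\beta^{\circledast l}$ is then divisible by $q$, so $\beta^{\circledast(l+1)}=0$. ∎

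## 6. Proof of Theorem B

Until the last step, $M$ is simply connected. Write $L$ for length and $X^{<t}$ for the paths in $X$ of length less than $t$.

Call a homotopy equivalence of path spaces *bounded* if its maps and homotopies increase length by at most a constant. Attaching a fixed path is an example.

Fix $x\ne p$, and let $u$ generate $A_{d-1}$. By Lemma 5.2, the classes $w^i$ and $w^iu$ form a basis of $A$. Let $\ell_i$ be the critical level of $w^i$ in $P_{x,x}$. Concatenation gives $\ell_{i+j}\le\ell_i+\ell_j$.

**Lemma 6.1.** *There is $D\ge0$ such that, for all $i\ge1$, the class $\delta(w^i)$ has critical level at least $\ell_i-D$ in $P_{x,p}$.*

*Proof.* By Lemma 5.1, $\delta(w^i)$ is a nonzero multiple of $w^{i-1}u$. We recover $w^i$ from it at bounded cost in length.

If $h=1$, then $M$ is a homology sphere and $A=\mathbb F[u]$. Multiply by $u$.

If $h\ge2$, then $A_{(i-1)\nu-d+1}=0$. Since $u$ is primitive, the component of $\Delta(w^{i-1}u)$ in $A_{(i-1)\nu}\otimes A_{d-1}$ is $w^{i-1}\otimes u$. Capping with $\omega$ therefore gives a nonzero multiple of $w^{i-1}$, without raising the level. Now multiply by $w$. ∎

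Say that a space of paths $X$ has property $(\ast)$ if there is $C$ such that, for all $i\ge1$:

* **(a)** $H_j(X^{<t})\to H_j(X^{<t+C})$ is zero if $j>i\nu+C$ and $t<\ell_i-C$;
* **(b)** $H_j(X,X^{<t})\to H_j(X,X^{<t+C})$ is zero if $j<i\nu-C$ and $t>\ell_i+C$.

This property is preserved by bounded equivalences and by finite disjoint unions.

**Lemma 6.2.** *The space $\Omega$ has property $(\ast)$.*

*Proof.* Fix $i$ and put $s=\ell_i-D$. We treat two cases together.

* Case (a): $b\in H_j(\Omega^{<t})$, with $j>i\nu+1$ and $t\le s-1$.
* Case (b): $b\in H_j(\Omega,\Omega^{<t})$, with $j<i\nu$ and $t\ge\ell_i+2$.

Represent $b$ by a class $[B]$ on a finite simplicial pair $(B,B')$ of dimension at most $j$, with $B'=\emptyset$ in case (a). Represent $w^i$ by a class $[Z]$ on a finite complex $Z$ of dimension $i\nu$ mapping to $P_{x,x}^{<\ell_i+1}$.

The class $\delta(w^i)$ spans its homology group. So by Lemma 6.1 there is
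$$\xi\in H^{i\nu+1-n}(P_{x,p},P_{x,p}^{<s})\quad\text{with}\quad\langle\xi,\delta(w^i)\rangle=1.$$

*The square.* Write points of $Y=Z\times B\times I^2$ as $(\gamma,\eta,\sigma,\tau)$, identifying points of $Z$ and $B$ with their loops. Fix $\varepsilon>0$ smaller than $1$, the injectivity radius and $\operatorname{dist}(x,p)$. On the open set $N=\{\operatorname{dist}(\gamma(\sigma),\eta(\tau))<\varepsilon\}$ define
$$g=\gamma|_{[0,\sigma]}\cdot\mu\cdot\eta|_{[\tau,1]}\in P_{x,p},\qquad f=\eta|_{[0,\tau]}\cdot\bar\mu\cdot\gamma|_{[\sigma,1]}\in P_{p,x}.$$
Here $\mu$ is the short geodesic from $\gamma(\sigma)$ to $\eta(\tau)$, and each piece takes one third of the time. We have $L(f)+L(g)\le L(\gamma)+L(\eta)+2$.

Let $\theta$ be the pullback of the Thom class of the diagonal of $M$ under $(\gamma(\sigma),\eta(\tau))$. Let $\Sigma\subset N$ be the compact set where $\gamma(\sigma)=\eta(\tau)$ and $L(g)\ge s$. Then
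$$\zeta=\theta\cup g^*\xi\in H^{i\nu+1}(N,N\setminus\Sigma)\cong H^{i\nu+1}(Y,Y\setminus\Sigma).$$
On the neighbourhood $N'=N\cap\{L(g)>s-1\}$ of $\Sigma$ we have
$$L(f)<L(\eta)+D+4. \tag{5}$$

Subdivide chains in $Y$ with respect to the cover $\{N',Y\setminus\Sigma\}$, cap with a relative cocycle for $\zeta$, and apply $f$. Up to sign this is a chain map. It sends a chain supported in $Y'\subset Y$ to one supported in $f(N'\cap Y')$.

Apply this map to $[Z]\times[B]\times[I^2]$. The corners of $I^2$ do not meet $N$. So each edge $E$ of the square gives a class $b_E=f_*(\zeta\cap[Z\times B\times E])$. By (5),
$$\sum_E\pm b_E=0$$
in $H_j(P_{p,x}^{<t+D+4})$ in case (a), and in $H_j(P_{p,x},P_{p,x}^{<t+D+4})$ in case (b). We compute the four terms.

*The edge $\tau=0$.* Here $f$ depends only on $(\gamma,\sigma)$. In case (a), the map from $N'$ to $P_{p,x}^{<t+D+4}$ factors on this edge through an open subset of $Z\times I$, which has dimension less than $j$. In case (b), $L(f)<\ell_i+2\le t$. In both cases $b_E=0$.

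*The edge $\sigma=0$.* Here $g$ depends only on $(\eta,\tau)$. So $\Sigma$ meets this edge in a set $Z\times\Sigma_1$, and $\zeta$ is pulled back from $H^{i\nu+1}(B\times I,(B\times I)\setminus\Sigma_1)$. In case (a), $L(g)<t+1\le s$, so $\Sigma_1$ is empty. In case (b), the group vanishes because $\dim(B\times I)<i\nu+1$. So $b_E=0$.

*The edge $\sigma=1$.* Here $N$ has the form $Z\times N_1$, and $f$ factors through $N_1$. On all of $N_1$ we have $L(f)<L(\eta)+1$. So we may compute with $N$ in place of $N'$ and regard $\xi$ as an absolute class. We get
$$b_E=\pm f_*\big(g^*\xi\cap([Z]\times b_1)\big),\qquad b_1=\theta\cap[B\times I].$$
The class $b_1$ has degree $j+1-n<j$, so it comes from a simplicial pair of dimension less than $j$. By naturality, $b_E$ comes from the $j$-th homology of that pair. So $b_E=0$.

*The edge $\tau=1$.* Here $g=\gamma|_{[0,\sigma]}\mu$ and $\zeta$ depend only on $(\gamma,\sigma)$. Up to parametrization, $f=\eta\cdot f_0(\gamma,\sigma)$, with $L(f_0)<D+4$ on $N'$. Hence
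$$b_E=\pm b\cdot z,\qquad z=f_{0*}(\zeta\cap[Z\times I])\in H_0(P_{p,x}^{<D+4}).$$
The map $(\gamma,\sigma)\mapsto\gamma|_{[0,\sigma]}$ sends $[Z\times I]$ to a class in $H_*(P_{x,M},P_{x,x})$ with boundary $\pm w^i$. By the definition of $\delta$, the augmentation of $z$ is $\pm\langle\xi,\delta(w^i)\rangle=\pm1$.

*Conclusion.* Every path from $p$ to $x$ of length less than $D+4$ deforms, with bounded increase of length, to one of finitely many broken geodesics. Since $M$ is simply connected, all such paths are homotopic through paths of length less than some $D'\ge D+4$. This constant depends only on $D$ and the metric.

Thus $b$, with a fixed path attached, vanishes at level $t+D'$. Attaching the reverse path shows that $b$ vanishes at level $t+C$, with $C$ independent of $i$, $j$ and $t$. ∎

**Lemma 6.3.** *For any closed connected Riemannian manifold, if $\Omega$ has property $(\ast)$ then so does $\Lambda$.*

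*Proof.* For a small convex open set $U$, conjugating by short geodesics gives a bounded equivalence $\Lambda_U\simeq\Omega$.

Suppose $(\ast)$ holds over $U$, $V$ and $U\cap V$ with constant $C$. Take a class at level $t$ over $U\cup V$, with $(j,t)$ in the range of (a) or (b) for the constant $2C+1$. Its Mayer–Vietoris boundary dies at level $t+C$. At that level the class therefore comes from $U$ and $V$, so it dies at level $t+2C$. Now induct over a finite convex cover. ∎

**Linearity of $\ell_i$.** Let $C$ be a constant in $(\ast)$ for $\Lambda$. The class $\hat\omega^{\circledast m}$ is nonzero and has degree $m\nu-n+1$. Put $c_m=\operatorname{Cr}(\hat\omega^{\circledast m})$, and fix $m_0$ with $m_0\nu>n+C$. Property $(\ast)$ gives
$$c_m\le\ell_{m+m_0}+2C,\qquad c_{i+m_0}\ge\ell_i-C.$$

The sequence $\ell_i$ is subadditive, and $c_m$ is superadditive by (1). Put $\lambda=\lim\ell_i/(i\nu)$. Fekete's lemma and the first inequality give $\ell_i\ge\lambda i\nu$ and $c_m\le\lambda m\nu$. The second inequality then gives
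$$\lambda i\nu\le\ell_i\le\lambda(i+m_0)\nu+C.$$
Also $\lambda\nu\ge c_1>0$, since short loops retract to constant loops.

**End of the proof.** Let $\pi_1M$ be finite, and define $\ell_i$ and $\lambda$ using $\widetilde M$. Each of the finitely many components of $\Omega M$ is boundedly equivalent to $\Omega\widetilde M$. So $\Lambda M$ has property $(\ast)$ by Lemma 6.3. Since $\ell_i=\lambda i\nu+O(1)$, after enlarging $C$ we have:

* $H_j(\Lambda^{<t})\to H_j(\Lambda^{<t+C})$ is zero for $t<\lambda j-C$;
* $H_j(\Lambda,\Lambda^{<t})\to H_j(\Lambda,\Lambda^{<t+C})$ is zero for $t>\lambda j+C$.

Hence $H_j(\Lambda^{<t})\to H_j(\Lambda)$ is zero for $t<\lambda j-C$ and onto for $t>\lambda j+2C$. This gives B.1 in homology. It gives B.1 in cohomology by duality, since $\mathcal H$ injects into $H^*(\Lambda)$.

For B.2, let $b\in H_j(\Lambda^{<t})$ die in $\Lambda$. If $t<\lambda j-C$, it dies at level $t+C$. Otherwise put $t'=t+2C+\lambda+1$. At level $t'$, the class $b$ is the boundary of a class in $H_{j+1}(\Lambda,\Lambda^{<t'})$. That class dies at level $t'+C$, and so does $b$. ∎

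## 7. Proof of Theorem C

Coefficients are now rational. Let $M=S^2\times S^2$, and let $Y\subset M$ be the hypersurface of orthogonal pairs. Then $Y\cong SO(3)$, and each projection $Y\to S^2$ is a quotient by a subgroup $SO(2)$.

The Sullivan model of $\Lambda S^2$ [VS] is free on $x,y,\bar x,\bar y$, of degrees $2,3,1,2$, with
$$\mathrm dx=\mathrm d\bar x=0,\qquad \mathrm dy=x^2,\qquad \mathrm d\bar y=-2x\bar x.$$

**Lemma 7.1.** *The map $\Lambda Y\to\Lambda M$ is zero on rational homology in positive degrees.*

*Proof.* The algebra $H^*(\Lambda M)$ is generated by classes pulled back from the two factors. So it suffices to show that each projection $\Lambda Y\to\Lambda S^2$ is zero on cohomology in positive degrees.

Right multiplication by the loop $SO(2)$ exchanges the two components of $\Lambda Y$ and preserves the projection. The contractible component is doubly covered by $\Lambda S^3$. By transfer, it suffices to treat the map $\Lambda S^3\to\Lambda S^2$ induced by the Hopf map. On models, this map kills $x$ and $\bar x$.

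Give a monomial the weight equal to its number of factors $x$ and $\bar x$. The differential raises weight by exactly two. The monomials of weight zero and positive degree are $\bar y^k$ with $k\ge1$ and $y\bar y^k$ with $k\ge0$. They have distinct degrees, and none is closed. So every cocycle of positive degree lies in the ideal $(x,\bar x)$ and maps to zero. ∎

**The metrics.** Fix a collar $Y\times(-5,5)$ with coordinate $r$, and a metric $g_1$ equal to $g_Y+dr^2$ on it. Define
$$g_k=\phi_k(r)^2g_Y+dr^2$$
on the collar, and $g_k=g_1$ elsewhere. Here $0<\phi_k\le1$, $\phi_k(0)=1/k$, and $\phi_k=1$ for $|r|\ge1$. In particular $g_k\le g_1$.

**Upper bound.** Choose $0<t_0<\frac12$ so small that radial contraction of any $g_1$-ball of radius $2t_0$ does not increase length. For $g_k$, cover $\Lambda^{<2t_0}$ by two open sets:

* $O_1$, the loops based in $\{|r|<4\}$;
* $O_2$, the loops based outside $\{|r|\le2\}$.

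Loops in $O_2$ stay where $g_k=g_1$. So $O_2$ and $O_1\cap O_2$ deformation retract to their constant loops. Thus $O_2$ has the homotopy type of an open subset of $M$, and $O_1\cap O_2\simeq Y\sqcup Y$. By Mayer–Vietoris, $H_j(O_1)\to H_j(\Lambda^{<2t_0})$ is onto for $j>4$.

Loops in $O_1$ stay in the collar. Hence $O_1\to\Lambda M$ factors through $\Lambda Y$ up to homotopy. Lemma 7.1 gives $d_{g_k}(t_0)\le4$.

**Lower bound.** Write $H_*(\Omega S^2)=\mathbb Q[u]$, with $\deg u=1$. The cocycle $\bar x\bar y^k$ restricts to a nonzero class on $\Omega S^2$. So $u^{2k+1}$ has nonzero image in $H_*(\Lambda S^2)$.

Base all loops at a point of $Y$. Choose $a\in H_1(\Omega M)$ and $b\in H_2(\Omega Y)$ that the first projection sends to $u$ and $u^2$. The class $b$ exists because $Y\to S^2$ is an isomorphism on $\pi_3$.

Both classes are carried by loops of $g_1$-length at most some $L_0$, with the loops for $b$ lying in $Y$. For $g_k$, the Pontryagin product $ab^k$ is therefore carried by loops of length at most $L_0+k(L_0/k)=2L_0$. Its image in $H_{2k+1}(\Lambda M)$ is nonzero, because it projects to the image of $u^{2k+1}$. With $t_1=2L_0$ we get $d_{g_k}(t_1)\ge2k+1$.

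Finally, choose an integer $N$ with $Nt_0\ge t_1$. Eliashberg's inequality, with $C$ independent of the metric, would give
$$2k+1\le d_{g_k}(Nt_0)\le4N+(N-1)C$$
for every $k$. This is impossible. ∎
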